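\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\IA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bad}{Bad}

\begin{document}

\title{On uniformly rational families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\to S$ be a smooth projective morphism of smooth complex varieties with stably rational generic fibre. We prove that it has Zariski local sections through every point. Moreover, some product $X\times\IA^N$ is covered by open sets which are $S$-isomorphic to open subsets of an affine space over $S$. This is a theorem of Grothendieck--Serre type in which no group acts. The main step is a Springer theorem over Noetherian local rings with infinite residue field: a smooth projective scheme with retract rational fibres and \'etale multisections of coprime degrees is locally a retract of affine space.
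\end{abstract}

\maketitle

\section{Introduction}

Gromov \cite[p.~885]{Gro89} asked whether a smooth rational variety can always be covered by open subsets of affine space. Bogomolov and B\"ohning \cite{BoBo13} call varieties with such a cover \emph{uniformly rational}. We consider the stable form of the problem in families.

\begin{question}\label{qFamily}
Let $X\to S$ be a smooth projective morphism of smooth complex varieties, with generic fibre rational over $\mathbb{C}(S)$. Is some $X\times\IA^N$ covered by open sets which are $S$-isomorphic to open subsets of an affine space over $S$?
\end{question}

If $S$ is a point, the answer is positive by Banecki \cite{Ban25}, who had earlier settled the analogue for retract rationality \cite{Ban24}. For general $S$, each fibre is rational by Kontsevich and Tschinkel \cite{KoTs19}, following Nicaise and Shinder \cite{NiSh19}. Their theorem does not say that the parametrizations of nearby fibres can be fitted together. It does not even produce a local section, so one is led to

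\begin{question}\label{qSection}
Let $X$ be a smooth projective scheme over a regular local ring, all of whose fibres are rational over their residue fields. Does $X$ have a section?
\end{question}

For projective homogeneous schemes this is the conjecture of Colliot-Th\'el\`ene and Panin, a companion of the Grothendieck--Serre conjecture; see \cite{Ces22b}. Quadrics are treated in \cite{Pan09}, \cite{PaGa26}, \cite{Tur26}, and schemes of Borel subgroups in \cite{Ces22a}. For tori and certain isotropic groups, Gille and Stavrova \cite{GiSt21} relate retract rationality of the generic fibre to properties over the base. All these works rely on the group or the quadratic form.

We answer Question \ref{qFamily} affirmatively (Theorem \ref{tMain}). We also answer Question \ref{qSection} affirmatively for unramified regular local rings with infinite residue field, in any characteristic, and here the fibres need only be retract rational (Theorem \ref{tRegular}).

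The paper is arranged as follows. Section \ref{sGeneral} contains examples and approximation lemmas. In Section \ref{sRetract} we adopt the plan of Panin's proof for quadrics \cite{Pan09}: a moving lemma gives multisections of coprime degrees, and a Springer theorem turns them into a section. For quadrics the latter is known, see \cite{GiNe21}. We prove it for all smooth projective families with retract rational fibres, even over singular bases (Theorem \ref{tSpringer}). The central point is a way to subtract one multisection from another (Proposition \ref{pSubtract}). In Section \ref{sStable} we pass from local retractions to local isomorphisms.

\section{General theory}\label{sGeneral}

Throughout, $R$ is a Noetherian local ring with maximal ideal $\mm$ and \emph{infinite} residue field $k$, and $X$ is a smooth projective $R$-scheme with geometrically connected fibres of dimension $n\ge1$. Fibres are taken over arbitrary primes, and their rationality properties refer to the residue fields. A \emph{form} is a section $\zeta$ of some $\OO(d)$, and $X_\zeta=\{\zeta\ne0\}$. A choice over a semilocal ring is \emph{general} if it is so on the closed fibres. We freely glue morphisms along unions of two closed subschemes.

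\begin{definition}
Let $Y$ be smooth over a Noetherian ring $P$. A \emph{chart} is an open subscheme of $Y$ which is a $P$-retract of an open subscheme of some $\IA^N_P$. We call $Y$ \emph{uniformly retract rational over $P$} if it is covered by charts. A variety over a field is \emph{retract rational} if it has a nonempty chart.
\end{definition}

Open subschemes of charts are charts, and stably rational varieties over infinite fields are retract rational. As in Saltman's criterion \cite{Sal84}, $Y$ is uniformly retract rational if and only if
\[
Y(B)\to Y(B/I)
\]
is onto for every local $P$-algebra $B$ and proper ideal $I$. Indeed, charts have this lifting property. For the converse, embed an affine open subset in $\IA^r_P$ and lift its tautological point to the local rings of $\IA^r_P$. We call this the \emph{universal case}. Every other case is obtained from it by base change.

\begin{example}\label{eFlag}
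Let $X$ be the scheme of parabolic subgroups of a given type in a reductive $R$-group. A fibre with a rational point contains an open cell, so it is rational. If $R$ is regular, a rational point of the generic fibre gives one on every fibre, by the valuative criterion along a chain of regular primes.
\end{example}

\begin{example}\label{eBrauer}
Let $R$ be a factorial local ring of a complex surface at a node. Then $\mathrm{Cl}(R^h)/\mathrm{Cl}(R)=\mathbb{Z}/2$ is the kernel of $\mathrm{Br}(R)\to\mathrm{Br}(\mathrm{Frac}\,R)$, see \cite[\S1]{Grot68}. A Severi--Brauer scheme of this class has projective spaces as fibres, but no section. So regularity matters in Question \ref{qSection}.
\end{example}

Let $U\subset\IA^r_P$ be closed with ideal $\fg$, and let $\zeta$ be a polynomial such that $U_\zeta$ is a chart. Then $U_\zeta$ is a retract of a neighborhood in $\IA^r_P$, and the retraction can be written
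\begin{equation}\label{fRho}
\rho(y)=y+\frac{N(y)}{1+L(y)},\qquad L,N_1,\dots,N_r\in\zeta^{-c}\fg .
\end{equation}
So $\rho(y)$ has no pole along $\zeta=0$ when $y$ solves the equations of $U$ modulo a high power of $\zeta(y)$. This idea comes from \cite{Ban24}.

Gabber's presentation lemma \cite[Theorem 3.1.1]{CHK97} gives the following.
\begin{itemize}
\item[(G)] Let $\Sigma$ be a finite set of closed points on a reduced divisor $Z$ in a smooth affine $n$-fold over an infinite field. There is an \'etale map $e$ from a neighborhood of $\Sigma$ to $\IA^n$ with this property: if $C$ and $C_0$ are the semilocal rings at $\Sigma$ and $e(\Sigma)$, then $Z$ is defined by some $h\in C_0$, and $C_0/h\simeq C/h$.
\end{itemize}

We need Banecki's theorem for finite sets of arbitrary points, so we include a proof.

\begin{proposition}[cf.\ \cite{Ban24}]\label{pField}
If $X_k$ is retract rational, then every finite subset $\Sigma\subset X_k$ lies in a chart.
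\end{proposition}

\begin{proof}
We may assume that $\Sigma$ consists of closed points of an affine open $U\subset\IA^r$. Choose a nonempty chart $U_\zeta$ with $\zeta|_\Sigma=0$, and apply (G) to $\{\zeta=0\}_{\rm red}$. Let $\xi\in U(C)$ be the tautological point. Then $\zeta(\xi)$ divides some $h^{c'}$.

For $m\gg0$ write $\xi=y_0+h^m\mu$ with $y_0\in C_0^r$ and $\mu\in C^r$. Put $y=y_0+h^mw$ over $C_1=C_0[w_1,\dots,w_r]_{1+(h)}$. As $C_0/h^m\simeq C/h^m$, we have $\fg(y)\subset(h^m)$, and $\zeta(y)$ divides $h^{c'}$. By \eqref{fRho}, $\rho(y)\in U(C_1)$. The substitution $w=\mu$ turns this point into $\xi$. Thus $\xi$ factors through a localization of a polynomial ring over $k$, and we spread out.
\end{proof}

\begin{lemma}\label{lTorsion}
For every Noetherian ring $C$ there is $t\ge1$ with the following property. If $C'$ is an \'etale $C$-algebra and $b\in C'$, then no nonzero element of $b^tC'$ is killed by a power of $b$.
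\end{lemma}

\begin{proof}
Take a primary decomposition $0=\bigcap Q_i$ and $t$ with $(\sqrt{Q_i})^t\subset Q_i$. It induces a primary decomposition in $C'$ with the same exponent. An element as in the statement lies in each primary ideal: by divisibility if $b$ is in its radical, and by the torsion condition if not.
\end{proof}

The retractions of different charts cannot be glued. They can, however, be combined near the diagonal.

\begin{lemma}\label{lSigma}
Let $Y\subset\IA^r_P$ be closed and uniformly retract rational over $P$. There are $L,N_1,\dots,N_r$ in the ideal $(z-y)$ of $\OO(Y)[z_1,\dots,z_r]$ such that
\[
\sigma(y,z)=y+N/(1+L)
\]
maps $\{1+L\neq0\}\subset Y\times\IA^r$ to $Y$, and $\sigma(y,z)=z$ for $z\in Y$.
\end{lemma}

\begin{proof}
Let $C$ be a Noetherian $P$-algebra with ideals $J,K$, where $J$ lies in the Jacobson radical. We claim: if $u\in Y(C)$ and $v\in Y(C/K)$ agree modulo $J+K$, then $v$ lifts to a point of $Y(C)$ congruent to $u$ modulo $J$. The lemma is the case where $C=\OO(Y)[z]_{1+(z-y)}$, $J=(z-y)$, $K$ is the ideal of $Y\times Y$, $u=y$ and $v=z$.

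We use Noetherian induction on $K\ne C$. Choose a chart $Y_a$ such that $a(v)$ is not nilpotent. For $y\in Y_a$ its retraction has the form
\[
\rho(y+w)=y+\frac{N(y,w)}{1+L(y,w)},\qquad L,N_i\in a^{-c}(w)\OO(Y)[w].
\]
Put $M=c+t$, where $t$ works for both $C$ and $C/K$. By induction we may change $u$ modulo $J$ so that $u\equiv v$ modulo an arbitrarily high power of $a(v)$. By Artin--Rees, $u\equiv v$ modulo $a(v)^MJ$. In particular $a(u)$ and $a(v)$ differ by a unit of $C/K$.

So $v$ is the image of $u+w$, with $w\in b^MJ^{\oplus r}$ and $b=a(u)$. The point $\rho(u+w)\in Y(C_b)$ is the image of some $u'\in u+b^tJ^{\oplus r}$. The values at $u'$ of the equations of $Y$ are divisible by $b^t$ and killed by a power of $b$. The same holds for $u'-v$ over $C/K$. By Lemma \ref{lTorsion} they all vanish.
\end{proof}

We record approximations by means of the following ring. Let $R\to B$ be a local homomorphism of Noetherian local rings, let $f\in\mm$, and let $\hat B$ be the $f$-adic completion. Let $A$ be the ring of $f$-adic Cauchy sequences in $B$, modulo the sequences that are eventually zero. Let $J\subset A$ be the ideal of null sequences.
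\begin{itemize}
\item[(A1)] $A$ is local and $A/J=\hat B$. Every finite subset of $J$ lies in $\epsilon J$ for some $\epsilon=(f^{n_\nu})_\nu\in J$.
\item[(A2)] Let $K\subset J$ consist of the null sequences with terms in a given ideal $I\subset B$; the case $K=J$ is allowed. By Artin--Rees, $f$ acts bijectively on $K$. Hence $K$ is also an ideal of $A_f$, it lies in the Jacobson radical of $A_f$, and $A=A_f\times_{A_f/K}A/K$. The same holds for finite flat $A$-algebras.
\item[(A3)] Data of finite presentation over $A$ or $A_f$ give data over $B$ or $B_f$, by taking the $\nu$-th term for $\nu\gg0$.
\end{itemize}

\begin{lemma}\label{lCurve}
Suppose $n\ge2$, and let $Z\subset X$ be a closed subset containing no fibre over $R_f$. Let $E\subset X_A$ be a finitely presented closed subscheme, finite over $A$, whose closed fibre embeds in $\IA^1$. Then there are forms $F_1,\dots,F_{n-1}$ of equal degree which cut out a smooth relative curve $\Gamma\supset E$ such that $\Gamma\cap Z$ is finite over $A_f$.
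\end{lemma}

\begin{proof}
Let forms $G_i$ of equal degree generate the ideal sheaf of $E$. Put $F_j=\sum H_{ij}G_i$ with general $H_{ij}$ of large degree $e\ge\dim B$. The closed fibre of $\Gamma$ is a smooth curve by Bertini, so $\Gamma$ is smooth.

Consider the fibre over a point of $\Spec\hat B_f$. Vanishing on a given positive-dimensional subvariety imposes more than $e$ conditions on $F_j$. Cutting $Z$ by one $F_j$ at a time, we see that the $(H_{ij})$ for which $\Gamma\cap Z$ is infinite form a set of codimension $>e$. By the dimension inequality, the closure of the union of these sets in the parameter space over $\hat B$ does not contain the closed fibre. So for general $H_{ij}$, the proper scheme $\Gamma\cap Z$ has finite fibres over $\Spec\hat B_f$. By (A2), this set contains all closed points of $\Spec A_f$.
\end{proof}

\section{Families with retract rational fibres}\label{sRetract}

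A \emph{multisection} over an $R$-algebra $B$ is a finite \'etale $B$-scheme with an $R$-morphism to $X$. The \emph{index} of $X$ is the greatest common divisor of the degrees of its multisections over $R$. Let $G(B)$ be the Grothendieck group of multisections under disjoint union. For Noetherian $B$ it is free on the connected multisections. An element of $G(B/I)$ is \emph{stably liftable} if it comes from $G(B)$.

\subsection{Rational curves}

\begin{lemma}\label{lLink}
Let $B$ be a Noetherian semilocal $R$-algebra with infinite residue fields, and let $I$ lie in its Jacobson radical. For every morphism $\gamma:\PP^1_{B/I}\to X$, the class $\gamma(0)-\gamma(\infty)$ is stably liftable.
\end{lemma}

\begin{proof}
We work over $B/I$. Let $\Gamma\subset X\times\PP^1$ be the graph, with ideal $\mathcal I$. For $d\gg0$ put $\mathcal N=(\mathcal I/\mathcal I^2)(d)$ and $\LL=\det\mathcal N$. Suppose $\alpha,\beta\in H^0(\LL)$ have disjoint \'etale divisors. We show that $\operatorname{div}\alpha-\operatorname{div}\beta$ is stably liftable. The lemma follows by comparing $\alpha=T_0\alpha'$ with $\alpha=T_1\alpha'$, where $\alpha',\beta$ are general and $T_0,T_1$ are the coordinates on $\PP^1$.

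General $F_1,\dots,F_{n-1}\in H^0(\mathcal I(d))$ span a trivial subbundle of $\mathcal N$ with quotient $\LL$. As $H^1(\OO_\Gamma)=0$, we can choose $F_n$ so that $F_1\wedge\dots\wedge F_n=\alpha-\beta$ in $H^0(\LL)$. Add general sections of $\mathcal I^2(d)$ to the $F_j$. They then cut out a flat relative curve $\Gamma^+\supset\Gamma$. It is smooth away from the zeros of $\alpha-\beta$, and it equals $\Gamma$ near $\operatorname{div}\alpha\cup\operatorname{div}\beta$.

By linkage \cite{PeSz74}, the annihilator of $\mathcal I$ in $\OO_{\Gamma^+}$ is $\omega_\Gamma\otimes\omega_{\Gamma^+}^{-1}=\LL^{-1}$. Locally it is generated by the determinant of a matrix expressing the $F_j$ in equations of $\Gamma$. So it maps to $\OO_\Gamma$ by multiplication with $\alpha-\beta$. View $\beta^{-1}$ as a section of this annihilator away from $\operatorname{div}\beta$, and put $\varphi=1+\beta^{-1}$. Then $\varphi=1$ off $\Gamma$ and $\varphi=\alpha/\beta$ on $\Gamma$. Hence $\operatorname{div}\varphi=\operatorname{div}\alpha-\operatorname{div}\beta$ as Cartier divisors on $\Gamma^+$.

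A general form $H$ of large degree through $\operatorname{div}\beta$ cuts out an \'etale divisor $\operatorname{div}\beta\sqcup r$ on $\Gamma^+$. Then $\varphi H$ is the restriction of a form which cuts out $\operatorname{div}\alpha\sqcup r$. Both are \'etale complete intersections, so they lift to $B$ by lifting their equations.
\end{proof}

\begin{proposition}\label{pClosed}
Suppose $X$ has index $1$ and $X_k$ is retract rational. Let $R\to B$ be a local homomorphism with $B$ Noetherian, and let $I$ be a proper ideal containing a power of $\mm$. Then every $x\in X(B/I)$ is stably liftable.
\end{proposition}

\begin{proof}
Let $z:\Spec R[u]/(p)\to X$ be a multisection of degree $\delta$. Every multisection has this form, as $k$ is infinite. It suffices to show that $\delta x$ is stably liftable. Put $B_1=B[u]/(p)$, and regard $x$ and $z$ as points of $X(B_1/IB_1)$.

Modulo $\mm$, both points lie in one chart by Proposition \ref{pField}. The retraction onto this chart extends to $\rho:\PP^N_k\setminus\Omega\to X_k$, with $\Omega$ of codimension at least $2$. Let $o\in\PP^N(k)$ be general. The lines joining $o$ to our two points avoid $\Omega$, since they do so on the closed fibres. Under $\rho$ they give rational curves from $\rho(o)$ to $x$ and to $z$.

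As $\rho$ is smooth at $o$, the relative tangent bundle of $X$ is ample on these curves. So $H^1$ of its twist by $\OO(-2)$ vanishes. Lift $\rho(o)$ to $B_1/IB_1$ by smoothness. The two curves then lift over this nilpotent thickening with prescribed end points. By Lemma \ref{lLink}, $x-z$ is stably liftable to $B_1$. Restricting scalars, we find that the multisection $x_1:\Spec B_1/IB_1\to\Spec B/I\to X$ is stably liftable to $B$.

It remains to compare $x_1$ with $\delta x$. A general complete intersection through $x$ lifts to a multisection $T$ over $B$, with reduction $x\sqcup r$. Choose a monic polynomial of degree $\delta$ over $\OO(T)$ which reduces to $p$ on $x$ and to a split separable polynomial on $r$. It defines a finite \'etale cover $T'\to T$, and $T'-\delta T$ reduces to $x_1-\delta x$.
\end{proof}

\subsection{Subtracting multisections}

Call $f\in\mm$ \emph{admissible} if there is a form $\zeta$ such that $X_\zeta$ is a chart meeting every fibre over $R_f$. The divisor $\{\zeta=0\}$ may contain the whole closed fibre, so no relative form of (G) applies to it. We use instead a line bundle on a curve.

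\begin{proposition}\label{pSubtract}
Let $f$ be admissible, let $B,\hat B,A$ be as in Section \ref{sGeneral}, and let $I\subset B$ be a proper ideal. Let $a$ and $\hat a$ be multisections over $B/I$ and $\hat B$ which are isomorphic over $\hat B/I\hat B$. Suppose there are multisections $z_+,z_-$ over $A$ with
\[
z_+\simeq z_-\sqcup\hat a\quad\text{over }\hat B .
\]
Then $a$ lifts to a multisection over $B$.
\end{proposition}

\begin{proof}
Let $K$ be as in (A2). The scheme $\Spec A/K$ is the union of $\Spec\hat B$ and a $B/I$-scheme, which meet in $\Spec\hat B/I\hat B$. So $a$ and $\hat a$ glue to a multisection over $A/K$, again denoted by $a$. By (A3) it suffices to lift it to $A$.

Choose a linear form $\ell$ such that $z_+$, $z_-$ and $a$ map into $U=X_\ell\subset\IA^r$. On $U$ we regard $\zeta$ as a polynomial, and we have the retraction \eqref{fRho}. Put $m=c+t$, with $t$ as in Lemma \ref{lTorsion} for $B$.

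\emph{Step 1: a curve through the three multisections.}
Choose a generator $u$ of $\OO(z_+)$ and compatible generators for $z_-$ and $a$. They have monic equations $p_+,p_-,p_a\in A[u]$ with $p_+\equiv p_-p_a$ modulo $J$. Let $y_+\in A[u]^r$ describe the map $z_+\to U$. The disjoint union $\Theta=z_-\sqcup a$ is a closed subscheme of $\IA^1_A$ with a map $y_\Theta$ to $U$.

By (A1), there is $\epsilon\in J$ such that $p_+$ and $y_+-y_\Theta$ have entries in $\epsilon J\OO(\Theta)$. Replace $p_+(u)$ and $y_+(u)$ by $p_+(u-\epsilon)$ and $y_+(u-\epsilon)$. As $p_+'$ is a unit on $\Theta$, now $p_+|_\Theta$ is $\epsilon$ times a unit, while $y_+-y_\Theta$ is divisible by $\epsilon$. Hence some $y_1\in y_++p_+A[u]^r$ restricts to $y_\Theta$.

Let $E$ be the intersection of $U\times\IA^1$ with the graph of $y_1$ over $\{p_+p_-p_a=0\}$. It contains $z_+$, $z_-$ and $a$. Lemma \ref{lCurve} for $X\times\PP^1$ gives a smooth curve $\Gamma\supset E$ such that, over $C=A_f$, the divisor $D=\Gamma\cap\{\zeta=0\}$ is finite.

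\emph{Step 2: an \'etale lift of $a$ on which $\{\zeta=0\}$ is finite.}
Put $\MM=\OO_\Gamma(z_+-z_-)$. Modulo $J$ we have $\MM\simeq\OO(a)$. The divisor $D+a$ over $C/K$ is finite, and $J$ lies in the Jacobson radical of $C$. So $\MM\simeq\OO(a)$ on $D+a$. The canonical section of $\OO(a)$ thus lifts to some $s\in H^0(D,\MM)$. Its zero scheme $V$ is finite over $C$ and equals $a\cap D$ modulo $K$.

Take an affine neighborhood of $a$ in $\Gamma\cap(U\times\IA^1)$ on which $\MM$ is trivial and $a$ has an equation $\tau$ modulo $K$. This is possible since $a$ is semilocal. Invert $f$. Then $s$ extends to a function $\tilde s$ with $\tilde s\equiv\tau v$ modulo $K$, where $v$ is invertible along $a$.

A small affine neighborhood $T$ of $a$ in $\{\tilde s=0\}$ is \'etale over $C$ and reduces to $a$ modulo $K$. All closed points of $V$ lie on $a$. Therefore $T\cap\{\zeta=0\}=V$.

\emph{Step 3: a finite lift.}
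Put $Q=\OO(T)/K\zeta^m\OO(T)$. Its spectrum is supported on $a\cup V$, so $Q$ is finite over $C$. By Nakayama, $Q$ is generated by the $u^i$ with $i<\deg p_a$. Hence $p(u)=0$ in $Q$ for some monic $p\equiv p_a$ modulo $K$, and $p\in A[u]$ by (A2). Put $A'=A[u]/(p)$, which is finite \'etale over $A$, and $C'=A'_f$. Then $C'\to Q$ is onto. Let $y\in C'^r$ lift the coordinates $y_T$ of $T\to U$, and put $b=\zeta(y)$.

We claim that the kernel of $C'\to Q$ is $Kb^mC'$. Both $T$ and $\Spec C'$ are \'etale over $C$ and contain $\Spec Q$. Near the diagonal copy of $\Spec Q$ in their fibre product, the two preimages of $\Spec Q$ therefore coincide. There the kernel generates the ideal $K\zeta(y_T)^m$, which contains $y-y_T$. So $b$ and $\zeta(y_T)$ differ by a factor congruent to $1$ modulo $K$. The claim follows by faithful flatness at the closed points of $\Spec C'$, all of which lie on $a$.

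Thus $\fg(y)\subset Kb^mC'$. By \eqref{fRho}, $\rho(y)\in U(C'_b)$ is the image of some $y'\in y+Kb^tC'^r$. The elements of $\fg(y')$ are divisible by $b^t$ and killed by a power of $b$. They vanish by Lemma \ref{lTorsion}, applied to each term of the sequences. So $y'\in U(C')$. It agrees with $a$ modulo $K$, and by (A2) it comes from a point of $U(A')$ lifting $a$.
\end{proof}

\subsection{A Springer theorem}

\begin{theorem}\label{tSpringer}
Suppose that all fibres of $X$ are retract rational and that $X$ has index $1$. Then $X$ is uniformly retract rational over $R$. In particular, $X(k)$ is nonempty and each of its points lifts to $X(R)$.
\end{theorem}

\begin{proof}
We use induction on $\dim R$. The hypotheses pass to $R_\pp$, so $X$ is uniformly retract rational over $R_f$ for all $f\in\mm$. For each prime $\pp\ne\mm$, a chart $X_\zeta$ meeting the fibre over $\pp$ gives an admissible $f\notin\pp$. So if all admissible elements are nilpotent in an $R$-algebra, then $\mm$ is nilpotent there.

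It remains to lift a point $x\in X(B/I)$ when $B$ is Noetherian and $R\to B$ is local.

\emph{Step 1: $x$ is stably liftable.}
We use Noetherian induction on $I$. By Proposition \ref{pClosed}, we may assume that some admissible $f$ is not nilpotent in $B/I$. Let $Y\to X$ be a torsor under a vector bundle with affine total space $Y\subset\IA^r$ \cite{Jou73}. Apply Lemma \ref{lSigma} to $Y$ over $R_f$. Choose $M$ such that $L$ and the $N_i$ lie in $f^{1-M}(z-y)\OO(Y)[z]$.

By induction there are multisections $z'$ and $z''$ over $B$ such that $z'$ is isomorphic to $a=z''\sqcup x$ modulo $I+(f^M)$. Write $z'$ as a point $y\in X(B')$. The isomorphism of \'etale schemes extends over $\hat B/I\hat B$. We can therefore glue $a$ modulo $I$ with $y$ modulo $f^M$. By smoothness, the result lifts to $\hat y\in X(\hat B\otimes_BB')$.

Lift $y$ and $\hat y$ to points of $Y$ congruent modulo $f^M$. Let $z\in(A\otimes_BB')^r$ lift $\hat y$. Then $z\equiv y$ modulo $f^M$, so $1+L(y,z)$ is a unit. Hence $\sigma(y,z)\in Y(A_f\otimes_BB')$ is defined, and it equals $\hat y$ modulo $J$. By (A2), $\hat y$ lifts to $A\otimes_BB'$. Proposition \ref{pSubtract}, with $\hat a=\hat y$ and $z_-=\emptyset$, shows that $a$ lifts to $B$. So $x=a-z''$ is stably liftable.

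\emph{Step 2: $x$ lifts.}
We use Noetherian induction on $B$. If $\mm B$ is nilpotent, lift $x$ modulo $\mm$ to $B/\mm B$ by Proposition \ref{pField}, glue with $x$, and extend by smoothness.

Otherwise choose an admissible $f$ which is nonzero in $B$. By induction, $x$ modulo $f$ lifts to $B/fB$. Glue with $x$ and extend to $\hat x\in X(\hat B)$. Step 1 in the universal case shows that $\hat x$ is stably liftable along $A\to\hat B$. Now Proposition \ref{pSubtract} applies with $a=x$ and $\hat a=\hat x$.
\end{proof}

\subsection{Regular base rings}

A regular local ring is \emph{unramified} if it contains a field or if its residue characteristic does not lie in $\mm^2$. The next proof adapts the cone construction in Chow's moving lemma \cite{Rob72}.

\begin{proposition}\label{pIndex}
If $R$ is regular and unramified and the generic fibre of $X$ has a rational point, then $X$ has index $1$.
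\end{proposition}

\begin{proof}
Let $E$ be a finite flat local complete intersection over $R$ with a map to $X$. Embed it in $X\times\PP^N$. A general finite complete intersection of large degree through $E$ is $E\sqcup r$ with $r$ \'etale, and a general one of the same degree is \'etale. So the index divides $\deg E$.

By Popescu's theorem \cite{Pop86}, $R$ is a filtered colimit of smooth algebras over $\Lambda$, a prime field or $\mathbb Z_{(p)}$. Replace $\Lambda$ and $R$ by the local rings $\Lambda(T)$ and $R(T)$. This is harmless, since multisections over $R(T)$ specialize to $R$ when $k$ is infinite. Now $\Lambda$ has an infinite residue field $\kappa$.

We are reduced to the following situation. The scheme $S$ is smooth, affine and connected, of relative dimension $e$ over $\Lambda$. The morphism $X\to S$ is smooth and projective and has a rational section. Finally $R=\OO_{S,s}$ for a closed point $s\in S_\kappa$. Put $F=X_s$ and $w=e+n$, and let $\bar X$ be a projective closure of $X$ over $\Lambda$.

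Consider normal integral schemes $\alpha$, finite over $\bar X$ and flat of relative dimension $e$ over $\Lambda$. Let $\deg\alpha\ge0$ be the degree over the generic point of $S$. Let $\Bad(\alpha)\subset F$ be the image of those points over $F$ at which $\alpha$ is not regular or not quasi-finite over $S$. If $\Bad(\alpha)=\emptyset$, then $\alpha_R$ is a finite flat local complete intersection, so the index divides $\deg\alpha$. We prove this divisibility for all $\alpha$ by induction on $\dim\Bad(\alpha)$. That suffices, because the rational section gives an $\alpha$ of degree $1$.

Let $F_\alpha$ be the intersection of $F$ with the image of $\alpha$. It is the union of $\Bad(\alpha)\neq\emptyset$ and a finite set. General forms of large degree define a finite morphism $\pi:\bar X\to\PP^w_\Lambda$, flat on $X$, with two properties:
\begin{itemize}
\item[(i)] $\pi$ is \'etale at the generic points of $F_\alpha$;
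\item[(ii)] there are only finitely many geometric pairs $(y',y)\in\alpha_\kappa\times F$ with distinct images in $\bar X$ and equal images in $\PP^w$, and for each of them $\alpha$ is regular at $y'$ and $\pi$ is \'etale at $y$.
\end{itemize}
For (ii), note that $\alpha_\kappa\times F$ has dimension $w$, and that equality of the images imposes $w$ conditions on $\pi$. Ramification at $y$ imposes one more. By normality, the non-regular points of $\alpha$ in $\alpha_\kappa$ form a set of dimension $<e$.

The scheme $\beta=\alpha\times_{\PP^w}X$ is flat over $\alpha$. By (i), its cycle is the graph of $\alpha$ plus a sum $\sum m_j\beta_j$ of other components. Replace each $\beta_j$ by the normalization of its closure in $\alpha\times\bar X$. By (ii), $\beta$ is regular and quasi-finite over $S$ at all points over $F$ outside the graph. Near a point of the graph where $\pi$ is \'etale, $\beta$ equals the graph. So $\Bad(\beta_j)$ lies in the ramification locus of $\pi$ in $F_\alpha$, and the induction hypothesis applies to $\beta_j$.

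Now form $\beta'$ in the same way, but compose $\alpha\to\PP^w$ with a general element of $\mathrm{PGL}_{w+1}(\Lambda)$. The dimension count in (ii) then covers all pairs, so the components of $\beta'$ have no bad points. The cycles $\beta$ and $\beta'$ are flat pullbacks of rationally equivalent cycles on $\PP^w$. Hence $\deg\alpha=\deg\beta'-\sum m_j\deg\beta_j$.
\end{proof}

A retract rational variety over an infinite field has a rational point. So Theorem \ref{tSpringer} and Proposition \ref{pIndex} give

\begin{theorem}\label{tRegular}
Let $R$ be an unramified regular local ring with infinite residue field. Every smooth projective $R$-scheme with retract rational fibres is uniformly retract rational over $R$. It has a section, and indeed one through every rational point of the closed fibre.
\end{theorem}

By Example \ref{eFlag}, the conjecture of Colliot-Th\'el\`ene and Panin for such rings is the homogeneous case of this theorem.

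\section{Families with stably rational fibres}\label{sStable}

\subsection{Germs along a section}

A \emph{germ} over a Noetherian ring $P$ is a smooth affine $P$-scheme $W$ with a section, up to shrinking around the section. Its ring is $\OO(W)_{1+\mathfrak i}$, where $\mathfrak i$ is the ideal of the section. An \'etale map of germs gives a faithfully flat map of rings. A germ is \emph{trivial} if it is isomorphic to $(\IA^n_P,0)$.

\begin{lemma}\label{lExchange}
Let $e:W\to\IA^n$ be an \'etale map of germs, with rings $C_0\subset C$. Let $h\in C_0$ be a nonzerodivisor with $C_0/h\simeq C/h$. Suppose $W_h$ admits an open immersion $\varphi$ into $\IA^n_P$. Then the germ $W\times\IA^n$ is trivial.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the ring of the germ
\[
\{(x,x',w)\in W\times W\times\IA^n\mid e(x')-e(x)=h(x)^mw\}.
\]
Here $h(x)$ and $h(x')$ differ by a unit. The map $(x,w)$ is \'etale, so the ring $C_1$ of $W\times\IA^n$ is a subring of $\mathcal C$. Let $D\varphi\in\mathrm{GL}_n(C_h)$ be the derivative of $\varphi$ in the coordinates $e$. By Taylor's formula, for large $m$ the vector
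\[
h(x')^{-m}D\varphi(x')^{-1}\bigl(\varphi(x)-\varphi(x')\bigr)
\]
lies in $\mathcal C^n$ and equals $-w$ to first order along the section. Fix such an $m$.

The flat map $C_0\to C$ is bijective modulo $h$ and on the section. So $C=C_0+h^M\mathfrak i^2$ for all $M$. Choose $\psi$ and $\Delta$ over $(C_0)_h$ congruent to $\varphi$ and $D\varphi$ modulo $h^M\mathfrak i^2$, with $M\gg m$. Then $\Delta$ is invertible. Put
\[
y=e(x'),\qquad w'=h(y)^{-m}\Delta(y)^{-1}\bigl(\varphi(x)-\psi(y)\bigr).
\]
Again $w'\in\mathcal C^n$ equals $-w$ to first order. So $(y,w')$ is \'etale, and it embeds the ring $C_2$ of $(\IA^{2n},0)$ in $\mathcal C$.

By faithful flatness, $C_i=\mathcal C\cap(C_i)_h$. The formulas for $y$ and $w'$ then give $C_2\subset C_1$. Conversely, $\varphi(x)=\psi(y)+h(y)^m\Delta(y)w'$ has entries in $(C_2)_h$. As $\varphi$ is an open immersion, the coordinates of $x$ lie in $(C_2)_h$, and so do those of $w$. Hence $C_1=C_2$.
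\end{proof}

\begin{lemma}\label{lTube}
Suppose $X$ is uniformly retract rational over $R$ and $n\ge2$. Let $f\in\mm$, and let $\zeta$ be a form such that, over $R_f$, the scheme $X_\zeta$ meets every fibre and is open in $\IA^n$. Let $R\to B$ be local with $B$ Noetherian, and let $y\in X(B)$. Then the germ of $X\times\IA^n$ along $(y,0)$ is trivial over $P=B_f$.
\end{lemma}

\begin{proof}
Choose an affine open $U\subset\IA^r$ of $X$ containing $y$, and a nowhere vanishing relative tangent vector $v$ at $y$. Put $\epsilon=(f^\nu)_\nu\in A$. The point $y+\epsilon v\in U(A/\epsilon^2)$ lifts to $b=y+\epsilon v'\in U(A)$, with $v'$ unimodular. Apply Lemma \ref{lCurve} to
\[
E=U\cap\{y+uv'\mid u(u-\epsilon)=0\}.
\]
We get a smooth curve $\Gamma=\{F_1=\dots=F_{n-1}=0\}$ through $y$ and $b$, with $D=\Gamma\cap\{\zeta=0\}$ finite over $A_f$. As $b\equiv y$ modulo $J$, we have $\OO(b)\simeq\OO(y)$ on $D+y$. By (A3), we obtain the same data over $P$. There $y$ and $b$ are disjoint, because $b-y=f^\nu v'$.

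Choose a form $F_0$ over $P$, of the same degree as the $F_j$, which vanishes on $b$ and is invertible along $y$. Over $P[\tau_1,\dots,\tau_{n-1}]_{1+(\tau)}$, the equations $F_j=\tau_jF_0$ define a smooth relative curve with section $b$. The divisor $\mathcal D$ of $\zeta$ on it is finite over this base. Along $y$, the total space has the same germ as $X_P$. Let $C$ be the ring of this germ.

Lift the canonical section of $\OO(y)|_D$ to $s\in H^0(\mathcal D,\OO(b))$. Let $s_b$ be the canonical section of $\OO(b)$. They have no common zero. By the isomorphism on $D+y$, there is $e_n\in C$ which equals $s/s_b$ on $\mathcal D$ and is an equation of $y$ on $\Gamma$. Then $e=(\tau,e_n)$ is an \'etale map of germs. Let $C_0$ be the ring of its target.

The map $(\tau,(s:s_b))$ is finite on $\mathcal D$. The preimage of the origin is $D\cap y$, a closed subscheme of $\Spec P$. So $C/\zeta$ is finite over $C_0$, and by Nakayama $C/\zeta=C_0/\mathfrak h$ for an ideal $\mathfrak h$. As $e$ is an \'etale map of germs, $\mathfrak hC=\zeta C$. Thus $\mathfrak h$ is invertible and trivial along the section, so it is generated by a nonzerodivisor. Lemma \ref{lExchange} applies.
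\end{proof}

\subsection{Local isomorphisms}

\begin{theorem}\label{tStable}
Suppose $X$ is uniformly retract rational over $R$ and all its fibres are stably rational. Let $x\in X(k)$. Then for some $N$, the point $(x,0)\in X\times\IA^N$ has a neighborhood which is $R$-isomorphic to an open subscheme of $\IA^{n+N}_R$.
\end{theorem}

\begin{proof}
We use Noetherian induction on $R$, and we may multiply $X$ by projective spaces. Note that open immersions of smooth affine schemes into $\IA^n$ lift over nilpotent thickenings of the base. So if $R$ is Artinian, we may assume that $R=k$ and that $X$ is rational. Then the assertion follows from (G) and Lemma \ref{lExchange}.

Otherwise let $\pp\ne\mm$ be a minimal prime. By the same remark and spreading out, we may assume that Lemma \ref{lTube} applies for some $f\in\mm\setminus\pp$. Let $W$ be an affine neighborhood of $(x,0)$ in $X\times\IA^n$, with \'etale coordinates $\eta$. Let $O$ be its local ring at $(x,0)$, and let $y\in W(O)$ be the tautological point. Shrink $W_O$ so that $\eta-\eta(y)$ generates the ideal of $y$. Consider the $O$-scheme
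\[
W(M)=\{(x',w)\mid\eta(x')-\eta(y)=f^Mw\}.
\]

We claim that for $M\gg0$, a neighborhood of $\{f=0\}$ in $W(M)$ is open in an affine space over $O$. By Lemma \ref{lTube} and a translation, the germ of $W$ along $y$ is trivial over $O_f$. After a linear change, a trivialization is an open immersion
\[
\eta-\eta(y)+N/(1+L)
\]
of $\{1+L\ne0\}$, with $L$ in the ideal of $y$ and the entries of $N$ in its square. Divide it by $f^M$. For large $M$, the result extends over $\{f=0\}\subset W(M)$ and equals $w$ modulo $f$. It is an isomorphism over $f=0$ and an open immersion over $f\ne0$. So it is \'etale and universally injective, which proves the claim.

Fix this $M$. The claim persists if $W$ is multiplied by an affine space. Near its closed fibre, $W(M)$ does not depend on the choice of $\eta$. By induction applied to $R/f^M$, we may therefore assume that $\eta:W\to\IA^q$ is an open immersion modulo $f^M$ and sends $(x,0)$ to the origin. By the lifting property, its inverse lifts to a map $\theta:\Spec\OO_{\IA^q_R,0}\to W$. Write $\eta(\theta(\tau))=\tau+f^M\kappa(\tau)$, and consider
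\[
\{(x',\tau,w)\mid\eta(x')-\tau=f^Mw\}.
\]
Eliminating $\tau$ identifies this scheme with $W\times\IA^q$. On the other hand, its equation reads
\[
\eta(x')-\eta(\theta(\tau))=f^M\bigl(w-\kappa(\tau)\bigr).
\]
So near the point in question it is the pullback of $W(M)$ under $\theta$. By the claim, it is there open in an affine space over $R$.
\end{proof}

We can now answer Question \ref{qFamily}.

\begin{theorem}\label{tMain}
Let $S$ be a smooth variety over an algebraically closed field of characteristic zero. Let $X\to S$ be smooth and projective of relative dimension $n$, with generic fibre stably rational over the function field of $S$. Then:
\begin{itemize}
\item[(1)] every closed point of $X$ lies on a Zariski local section of $X\to S$;
\item[(2)] for some $N$, the scheme $X\times\IA^N$ is covered by open subsets which are $S$-isomorphic to open subsets of $S\times\IA^{n+N}$.
\end{itemize}
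\end{theorem}

\begin{proof}
By \cite[Theorem 1]{KoTs19}, rationality passes from the generic fibre to every closed fibre of a smooth proper family over a smooth curve, over any field of characteristic zero. Apply this to a suitable $X\times\PP^j$ along chains of regular primes in the local rings of $S$. It shows that all fibres of $X\to S$ are stably rational.

Now Theorem \ref{tRegular} gives (1), and Theorem \ref{tStable} gives a neighborhood as in (2) of each closed point $(x,0)$. As $X$ is quasi-compact, one $N$ works for all $x$. The translates of these neighborhoods cover $X\times\IA^N$.
\end{proof}

\begin{example}
Theorem \ref{tMain} applies to smooth families of cubic fourfolds whose generic fibre contains two disjoint planes. It also applies to smooth families of intersections of two quadrics whose generic fibre contains a line. The planes or the line need only be defined over the function field of $S$. Their closures may degenerate arbitrarily.
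\end{example}

\begin{remark}
Our argument does not bound $N$ in terms of $n$ alone, and it says nothing about Gromov's question without stabilization. Finite residue fields are not treated. For ramified regular local rings with infinite residue field, Theorem \ref{tSpringer} reduces Question \ref{qSection} to the conclusion of Proposition \ref{pIndex}, which we do not prove in that case.
\end{remark}

\end{document}
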